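\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\mathbf{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{Triple {H}urwitz numbers and {Z}ieve's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the positivity of Hurwitz numbers with three arbitrary ramification profiles. Zieve has conjectured that, when the parts of each profile have no common factor, the Riemann--Hurwitz formula is the only obstruction outside three Euclidean families. We prove this in every genus, including genus zero, and every sufficiently large degree $d$, for profiles whose average part is at most $d^c$ and whose largest part is at most $d^{1-\delta}$. Here $\delta>0$ is arbitrary and $c=c(\delta)>0$. We also show that, in each fixed genus, all but a proportion $e^{-c\sqrt d}$ of the triples allowed by the Riemann--Hurwitz formula are realized by branched covers. The proofs combine a $p$-adic gluing construction with the arithmetic of flat surfaces.
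\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{sec:intro}

The classical and monotone Hurwitz numbers compared by Goulden, Guay-Paquet and Novak in \cite{GGN} count transitive factorizations in which one or two factors have arbitrary cycle type and the others are transpositions. For one arbitrary factor they are given in genus zero by product formulas, from which their positivity is evident. Nothing of this kind is known when there are three arbitrary factors. Even deciding when the count is nonzero is an open problem, which goes back to Hurwitz \cite{Hu}.

A \emph{passport} of degree $d$ and genus $g\ge0$ is a triple $\lambda=(\lambda^0,\lambda^1,\lambda^\infty)$ of partitions of $d$ such that
\begin{equation}\label{eq:RH}
\ell(\lambda^0)+\ell(\lambda^1)+\ell(\lambda^\infty)=d+2-2g .
\end{equation}
We refer to the indices $0,1,\infty$ as \emph{colours}. The \emph{triple Hurwitz number} $H(\lambda)$ is the number of triples $(\sigma_0,\sigma_1,\sigma_\infty)$ in the symmetric group $\Sym(d)$ such that
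\begin{enumerate}
\item $\sigma_i$ has cycle type $\lambda^i$;
\item $\sigma_0\sigma_1\sigma_\infty$ is the identity;
\item the three permutations generate a transitive group.
\end{enumerate}
We call $\lambda$ \emph{realizable} if $H(\lambda)>0$. Equivalently, there is a connected cover $f\colon C\to\PP^1$, branched only over $0,1,\infty$, whose local degrees over $i$ are the parts of $\lambda^i$.

Common factors cause obstructions. If $g=0$ and all parts of $\lambda^0$ and $\lambda^\infty$ are even, then $f$ is a square, so $\lambda^1$ must split into two partitions of $d/2$. A second obstruction affects the \emph{Euclidean} passports
\begin{equation}\label{eq:euclid}
\lambda^i=(r_i,\dots,r_i,1),\qquad \{r_0,r_1,r_\infty\}=\{3,3,3\},\ \{2,4,4\}\text{ or }\{2,3,6\}.
\end{equation}
These are realizable exactly when $d$ has the form $x^2+y^2$ in the second case, and $x^2+xy+y^2$ in the other two \cite{PP}. Zieve's conjecture, recorded in \cite{Pe}, takes the following form for three branch points.

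\begin{conjecture}[Zieve]\label{conj:zieve}
A passport which is not Euclidean, and in which each partition has greatest common divisor $1$, is realizable.
\end{conjecture}

Liu, Sun, Xu, Ye and Zhou \cite{LSXYZ} have shown that this case implies the conjecture for any number of branch points.

\subsection{Main results and organization}

Our main result proves Conjecture~\ref{conj:zieve} in large degree, under a condition on the sizes of the parts alone.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are $c>0$ and $d_0$ with the following property. Let $\lambda$ be a passport of degree $d\ge d_0$ and of any genus. Suppose that each of its partitions has greatest common divisor $1$, average part at most $d^c$, and largest part at most $d^{1-\delta}$. If $\lambda$ is not Euclidean, then $\lambda$ is realizable.
\end{theorem}

\noindent
In particular, for each $B$, Conjecture~\ref{conj:zieve} has at most finitely many counterexamples with all parts at most $B$.

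Earlier existence theorems restrict either the shape of the passport or the arithmetic of its degree. The problem is solved when one partition has one part \cite{EKS}, has two parts \cite{Pa,BP}, or is a hook \cite{Bo}, and for several families in which nearly all parts of each partition are equal \cite{PP,AK}. The non-realizable passports have been computed for $d\le31$ \cite{Z,W+}. The closest result to ours is the recent theorem of Song, Wen and Zhang \cite{SWZ}, that every passport of prime degree is realizable. Theorem~\ref{thm:main} imposes no arithmetic condition on $d$.

Our second result has no hypothesis on the sizes of the parts.

\begin{theorem}\label{thm:ones}
Let $\lambda$ be a passport of degree $d$, and let $p$ be an odd prime with $d/2<p<d$ which is not a part of $\lambda$. If two of the partitions each have at least $d-p$ parts equal to $1$, then $\lambda$ is realizable.
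\end{theorem}

\begin{corollary}\label{cor:almost}
There is $c>0$ such that, for each fixed $g\ge0$ and all large $d$, the proportion of passports of degree $d$ and genus $g$ which are not realizable is at most $e^{-c\sqrt d}$.
\end{corollary}

We do not prove Conjecture~\ref{conj:zieve} in full. Theorem~\ref{thm:main} leaves out partitions with few parts or with a very large part, and we do not compute $d_0$.

In Section~\ref{sec:gluing} we attach a given cover to a cover which reduces to the Frobenius map modulo $p$. The ingredients come from the theory of stable reduction: Raynaud's auxiliary cover \cite{R}, Henrio's lemma on logarithmic differentials \cite{He}, and Wewers's lifting method \cite{We}. The idea of applying this theory to the existence problem is that of \cite{SWZ}. What is added here is the second cover, which may have many components and which frees the degree from being prime. In Section~\ref{sec:seeds} we turn the construction into a combinatorial criterion, and deduce Theorem~\ref{thm:ones} and Corollary~\ref{cor:almost}. Section~\ref{sec:flat} treats nearly Euclidean passports by means of Thurston's period coordinates \cite{Th} and quadratic forms. Theorem~\ref{thm:main} is proved in Section~\ref{sec:large}.

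\section{Gluing covers}\label{sec:gluing}

In this section we construct covers over a $p$-adic field. Let $p$ be an odd prime, $\FF$ the algebraic closure of $\FF_p$, and $W$ its ring of Witt vectors. Let $K$ be a finite extension of $W[1/p]$, enlarged whenever necessary, and $R$ its ring of integers. Since $\overline K\cong\CC$, a passport realized over $K$ is realizable.

\subsection{Tails}

Suppose that $T\in\FF((1/z))$ has a pole of order divisible by $p$ and that $dT\ne0$. The \emph{conductor} of $T$ is $1+\ord(dT/T)$. Call a multiset of at least two integers \emph{reduced} if its sum is a positive multiple of $p$ and no proper nonempty submultiset has sum divisible by $p$. The first lemma is due to Henrio \cite{He}.

\begin{lemma}\label{lem:tail}
If $\{\rho_0,\dots,\rho_h\}$ is reduced, there are distinct $a_0,\dots,a_h\in\FF$ such that $T=\prod(z-a_j)^{\rho_j}$ satisfies $dT/T=c\,dz/\prod(z-a_j)$ with $c\neq0$. In particular, $T$ has conductor $h$ at infinity.
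\end{lemma}

\begin{proof}
Put $a_0=0$. The $h-1$ homogeneous equations $\sum_j\rho_ja_j^l=0$, $1\le l<h$, have a nonzero solution $(a_1,\dots,a_h)$, and the equation with $l=0$ also holds. The $a_j$ take at least two values. If they took at most $h$ values, the Vandermonde determinant would show that the $\rho_j$ belonging to each value sum to $0$ in $\FF$, which is excluded. So they are distinct. The form $dT/T$ has $h+1$ simple poles and is $O(z^{-h-1})\,dz$, which gives the formula.
\end{proof}

We will also use the function $z^p+z^{-m}$, for $0<m<p$. It is unramified away from its poles, and has conductor $p+m$ at infinity.

\begin{lemma}\label{lem:normal}
Let $T\in\FF((1/z))$ have a pole of order $p$ and conductor $h\le2p-2$. Then $aT+a'=Z^p+Z^{p-h}$ for some $Z$ with a simple pole, $a\in\FF^\times$ and $a'\in\FF$. If $h<p$ we may take $a'=0$.
\end{lemma}

\begin{proof}
The terms of $T$ with exponent divisible by $p$ sum to a $p$th power. Changing $z$ and scaling $T$, we may therefore assume that $T=z^p+z^{p-h}+O(z^{p-h-1})$, where $p\nmid h$. If $h<p$, put $Z=z+\xi$ and divide the equation $Z^p+Z^{p-h}=T$ by $z^{p-h-1}$. If $h>p$, first translate $z$ and $T$ by constants to remove the term in $z^{p-h-1}$, then put $Z=z+\xi/z$ and divide by $z^{p-h-2}$. In both cases we get an equation for $\xi$ over $\FF[[1/z]]$ which reduces to $\varepsilon\xi^p-h\xi=\text{const}$, with $\varepsilon\in\{0,1\}$. Hensel's lemma applies.
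\end{proof}

\subsection{A logarithmic differential}

Fix integers $h_0,h_1,h_\infty\ge1$ and $n_1,\dots,n_j\ge2$, where $j\ge0$, with
\begin{equation}\label{eq:sum}
h_0+h_1+h_\infty+n_1+\dots+n_j=p-1 .
\end{equation}
For distinct points $b_1,\dots,b_j\neq0,1$ of the affine line, put
\[
\Pi=x^{h_0}(x-1)^{h_1}\prod_{k}(x-b_k)^{n_k},\qquad \eta=\frac{dx}{x(x-1)\Pi}.
\]

\begin{lemma}\label{lem:positions}
Over an algebraically closed field of characteristic $p$, the set of $(b_1,\dots,b_j)$ for which $\eta$ has residue zero at every $b_k$ is finite and nonempty. For each of them, $\eta$ has nonzero residue at $0$.
\end{lemma}

\begin{proof}
Put $N=\deg\Pi\le p-2$, $Q=\Pi/\prod(x-b_k)$ and $L=\sum_{a=1}^{p-1}x^{-a}/a$. Then $L'=-1/(x(x-1))+O(x^{-p-1})$.

If the residues vanish, partial fractions give $\eta=d(P/Q)+c\,dx/(x(x-1))$, with $\deg P<\deg Q=N-j$. Since $\eta=O(x^{-N-2})\,dx$, we get $P/Q-cL=O(x^{-N-1})$. If $c=0$ this forces $P=0$, which is absurd. Hence $c\ne0$, and
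\begin{equation}\label{eq:orth}
[x^{-a}]\,QL=0,\qquad 1\le a\le j .
\end{equation}

Conversely, homogenize \eqref{eq:orth} in each $b_k$. These are $j$ sections of an ample line bundle on $(\PP^1)^j$, so they have a common zero. At any common zero, $Q$ is a nonzero polynomial of degree $q\le N-j$, with $j'\le j$ distinct roots other than $0$ and $1$. There is a polynomial $P$ with $P/Q-L=O(x^{-q-j-1})$, and so
\[
\varphi=(P/Q)'+\frac1{x(x-1)}=O(x^{-q-j-2}).
\]
The function $\varphi$ is nonzero, having residue $-1$ at $0$, and it has at most $q+j'+2$ poles counted with multiplicity. Therefore $j'=j$, so that the $b_k$ are finite, distinct and different from $0,1$. Moreover $\varphi\,dx$ is a constant multiple of $\eta$, whose residues at the $b_k$ thus vanish. The set in question is consequently closed in $(\PP^1)^j$, nonempty, and contained in affine space. So it is finite.
\end{proof}

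Equations \eqref{eq:orth} are the orthogonality conditions for Gaussian quadrature with multiple nodes, read modulo $p$.

\subsection{The auxiliary cover}

A \emph{residue disc} of $\PP^1_K$ is the set of points with a given reduction. Let $\mathcal E$ be the ring of functions which are analytic and bounded on some annulus $1<|T|<1+\epsilon$. It is a henselian discretely valued field, with residue field $\FF((1/T))$ \cite{Ma}. If a finite cover of such an annulus defines an unramified $\mathcal E$-algebra, we call the residue algebra its \emph{boundary}. By the henselian property, two covers with isomorphic boundaries become isomorphic when $\epsilon$ is small enough.

Put $h_b=p-1+n_k$ for $b=b_k$. The next result is a case of Wewers's theory \cite{We}; we prove it in the form that we need.

\begin{proposition}\label{prop:aux}
Assume \eqref{eq:sum}. There are $b_1,\dots,b_j\in R$ and a geometrically connected cover $\alpha\colon A\to\PP^1_K$ of degree $p$ with the following properties. The points of $\mathcal B=\{0,1,\infty,b_1,\dots,b_j\}$ lie in distinct residue discs, and $\alpha$ is unbranched outside $\mathcal B$. Each $b\in\mathcal B$ is the centre of a closed disc $|X_b|\le1$ in its residue disc, such that the boundary of $\alpha$ is a field of degree $p$ over $\FF((1/X_b))$ in which $X_b$ has conductor $h_b$.
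\end{proposition}

\begin{proof}
Take a solution $(\bar b_k)$ over $\FF$ from Lemma~\ref{lem:positions}. Let $S=W[[s_1,\dots,s_j]]$, and let $b_k\in S$ be $s_k$ plus a lift of $\bar b_k$ to $W$. Let $q$ be the greatest common divisor of the summands in \eqref{eq:sum}. The equation $z^{(p-1)/q}=\Pi^{1/q}$ defines a tame cyclic cover $\mathcal Z\to\PP^1_S$, smooth over $S$ with geometrically connected fibres. Its group $H$ consists of roots of unity $\zeta\in\ZZ_p$, acting by $\zeta^*z=\zeta z$. By an \emph{eigenvector} in a $\ZZ_p[H]$-module we mean an element on which each $\zeta^*$ acts as multiplication by $\zeta$.

\emph{A Kummer class.} On a fibre of characteristic $p$, consider the eigenvector
\[
\omega=\frac{z\,dx}{x(x-1)}=z^p\eta .
\]
At a point over $b\in\mathcal B$, with ramification index $\varepsilon_b$, we have
\begin{equation}\label{eq:order}
1+\ord\omega=l_b:=\varepsilon_bh_b/(p-1),
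\end{equation}
and $\omega$ has no zeros or poles elsewhere. The Cartier operator sends $\omega$ to $z$ times the form with simple poles and with residues the $p$th roots of those of $\eta$. By Lemma~\ref{lem:positions} and Cartier's criterion, a nonzero multiple of $\omega$ is logarithmic exactly when $\eta$ has no residues at the $b_k$.

This is the case on the special fibre $Z$. We obtain a nonzero eigenvector in $\mathcal J[p](\FF)$, where $\mathcal J$ is the Jacobian of $\mathcal Z$. The eigenvectors form a finite flat direct factor of $\mathcal J[p]$, whose tangent space on the special fibre consists of the eigenvectors in $H^1(Z,\OO_Z)$. The corresponding line bundle on $\PP^1$ contains $z\OO(-\infty)$, so it has degree at least $-1$ and the tangent space vanishes. The factor is therefore \'etale, and our point lifts to $S$. Thus there is a rational function $u$ on $\mathcal Z$, with divisor divisible by $p$, which is an eigenvector modulo $p$th powers and constants, and for which $du/u$ restricts on $Z$ to a nonzero multiple of $\omega$.

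\emph{Local expansions.} Let $x_b=x-b$, or $1/x$ if $b=\infty$. At a point over $b$ the completed local ring is $S[[v]]$, with $v^{\varepsilon_b}=x_b$. It is factorial, so up to a constant and a $p$th power $u$ equals an element $u_b$ of the $\ZZ_p$-module $1+vS[[v]]$. After projecting, we may assume that $u_b$ is an eigenvector for the stabilizer of the point. Then, in any specialization of $S$ to a domain, the lowest term of $u_b-1$ has exponent congruent to $l_b$ modulo $\varepsilon_b$.

For $b\in\{0,1,\infty\}$ the least positive such exponent is $l_b$. For $b=b_k$ it is $l_b-\varepsilon_b$; let $\beta_k\in S$ be the corresponding coefficient of $u_b$. By \eqref{eq:order}, $\beta_k$ is not a unit. We claim that $S/(p,\beta_1,\dots,\beta_j)$ is Artinian. Let $\mathfrak q$ be a prime containing these elements. On the geometric fibre at $\mathfrak q$, the form $du/u$ is a nonzero holomorphic eigenvector, and it vanishes everywhere to at least the order of $\omega$. So it is a multiple of $\omega$, and $(b_k)$ modulo $\mathfrak q$ belongs to the finite set of Lemma~\ref{lem:positions}, which is defined over $\FF$. Hence $\mathfrak q$ contains every $s_k$, proving the claim.

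By Krull's theorem, $S/(\beta_1,\dots,\beta_j)$ has positive dimension. By the claim it is finite over $W$. So there is a local homomorphism $S\to R$ which kills all $\beta_k$. Specialize along it. Using \eqref{eq:order} again, we get for every $b\in\mathcal B$
\[
u_b=1+c_bv^{l_b}+O(v^{l_b+1}),\qquad c_b\in R^\times .
\]

\emph{The cover.} Adjoining $u^{1/p}$ gives a geometrically connected \'etale cover of $\mathcal Z_K$, which is Galois over $\PP^1_K$ with group $\ZZ/p\rtimes H$. Let $A$ be its quotient by $H$. Choose $\pi,\varpi\in R$ with $\pi^{p-1}=-p$ and $c_b\varpi^{l_b}=\pi^p$, and put $v=\varpi V$ and $X_b=V^{\varepsilon_b}$. The equation $(1+\pi y)^p=u_b$ reduces to $y^p-y=V^{l_b}$. Hence the boundary of $\alpha$ is a field of degree $p$, whose tame extension by $V$ is this Artin--Schreier field. In the latter, $\ord V=-p$, $\ord y=-l_b$, and $dV/V$ is a constant multiple of $dy/V^{l_b}$. So $X_b$ has conductor $l_b(p-1)$ there. Descending through the tame extension divides this by $\varepsilon_b$, and gives $h_b$.
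\end{proof}

\subsection{Sockets}

Let $\nu\in\{1,2\}$, and put $\beta(y)=y$ if $\nu=1$ and $\beta(y)=(y+2+y^{-1})/4$ if $\nu=2$. Let $1\le D<p$, with $D$ odd if $\nu=2$, and define a polynomial $\gamma$ of degree $D$ by
\begin{equation}\label{eq:gamma}
\gamma(\beta(y))=\beta(y^D).
\end{equation}
Thus $\gamma$ is a power or a Chebyshev polynomial. It is the identity when $D=1$, which is the only case needed before Section~\ref{sec:cyclic}. It fixes $0,1,\infty$, with local degrees $(D_0,D_1,D_\infty)$ equal to $(D,1,D)$ if $\nu=1$ and to $(1,1,D)$ if $\nu=2$. The other points in these three fibres have local degree $\nu$, and there are no further critical points.

Write $t_0=t$, $t_1=t-1$ and $t_\infty=1/t$ for local coordinates on the target. Let $\phi\colon Y\to\PP^1_K$ be a cover by a smooth projective curve, possibly disconnected. A \emph{socket} of order $m$ is an open disc $|w|<1$ in $Y$ of one of two kinds. For a socket \emph{at $i\in\{0,1,\infty\}$} we require $t_i\circ\phi=w^m$. For a socket \emph{at $b_k$} we require $\phi=\gamma(b_k+w^m)$.

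Sockets are supplied by Grothendieck's specialization theorem \cite[Exp.~XIII]{SGA}. If a cover has degree less than $p$ and its branch points lie in distinct residue discs, then over each residue disc it is a disjoint union of covers $w\mapsto w^m$.

\begin{theorem}\label{thm:glue}
Let $\rho^0,\rho^1,\rho^\infty$ be reduced multisets with sums $pD_0,pD_1,pD_\infty$, and let $m_1,\dots,m_j$ be positive integers, such that
\begin{equation}\label{eq:balance}
\sum_i(\#\rho^i-1)+\sum_k(m_k+1)=p-1 .
\end{equation}
There are $b_1,\dots,b_j\in R$, with $0,1,b_1,\dots,b_j$ in distinct residue discs, for which the following holds. Suppose that $\phi\colon Y\to\PP^1_K$ has disjoint sockets, one of order $m$ at $i$ for each negative element $-m$ of $\rho^i$, and one of order $m_k$ at each $b_k$. Suppose that every component of $Y$ contains one of them. Then there is a geometrically connected cover $f$ of degree $pD+\deg\phi$ whose source is divided into sets of three kinds:
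\begin{enumerate}
\item the complement of the sockets in $Y$, on which $f=\phi$;
\item for each colour $i$, a set over the residue disc of $i$, on which $f$ is branched only over $i$, with local degrees the positive elements of $\rho^i$;
\item a set on which $f=\gamma\circ f'$, where $f'$ is unramified and omits the residue discs of $0,1,\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:aux} with $h_i=\#\rho^i-1$ and $n_k=m_k+1$. We start from the disjoint union of $\gamma\circ\alpha$ and $\phi$, and make one replacement for each $b\in\mathcal B$.

Let $b=i$ be a colour. We may choose the coordinate $X_i$ so that $t_i\circ\gamma$ is a constant multiple of $T=X_i^{D_i}$. Consider the parts of $A$ and of the sockets at $i$ which lie over $|T|<1+\epsilon$. Their boundary is the product of a field of degree $pD_i$ and of a tame field of degree $m$ for each negative element $-m$ of $\rho^i$. Now take the function of Lemma~\ref{lem:tail} for $\rho^i$, and lift the $a_j$ to $R$. The boundary of the lifted function is the product of the completions of $\FF(z)$ at the poles. A tame extension of $\FF((1/T))$ is determined by its degree. At $z=\infty$, a $D_i$th root of the function has a pole of order $p$ and conductor $h_i$. So, by Lemma~\ref{lem:normal}, the two boundaries are isomorphic once the function is multiplied by a suitable unit.

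We may therefore remove the old parts over $|T|\le1$, and glue in the part of the $z$-line over $|T|<1+\epsilon$ along the annuli. The critical points of the lifted function, other than its zeros and poles, reduce to $z=\infty$. They lie outside the new piece if $\epsilon$ is small. This gives (2).

For $b=b_k$, do the same with $T=X_b$, the socket at $b_k$, and the function $z^p+z^{-m_k}$. Its conductor is $h_b\le2p-2$, so the boundaries agree after an affine change of the function. The new piece is unramified over the $x$-line, and we map it to the target by $\gamma$. This gives (3).

Each replacement alters some components of the preimage of an open disc in the target, and changes nothing outside a smaller closed disc. So the result is a smooth analytic curve, finite over $\PP^1_K$ and of the same degree as before. It is algebraic by rigid GAGA. Each piece removed was attached along a single annulus, so $A$ and the components of $Y$ remain connected after the removals. Each new piece is connected, and joins $A$ to the components which carry the relevant sockets. The result is thus connected, and the same argument applies over every finite extension of $K$.
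\end{proof}

\section{Seeds}\label{sec:seeds}

In this section we restate the case $D=1$ of Theorem~\ref{thm:glue} in terms of permutations. For a permutation $\sigma$ of $e$ points, let $v(\sigma)$ be $e$ minus its number of cycles.

\begin{definition}
A \emph{seed} of degree $e$ is a triple $(\sigma_0,\sigma_1,\sigma_\infty)$ in $\Sym(e)$ with product the identity, not necessarily transitive, in which some cycles are marked, at least one in each orbit. An orbit of genus $g'$ with $s'$ marks has \emph{cost} $g'+s'-1$, and the cost of the seed is the sum over its orbits. The seed \emph{fits} $\lambda$ if, for each $i$, the lengths of the unmarked cycles of $\sigma_i$ form a submultiset of $\lambda^i$.
\end{definition}

A seed of cost zero is thus a disjoint union of rational functions, each with one marked point. With $s$ marks in all, the cost equals $s-e+\frac12\sum v(\sigma_i)$. We need an easy case of Boccara's theorem \cite{Bo}.

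\begin{lemma}\label{lem:tree}
Let $I$ and $J$ be partitions of $n$ whose only common subsums are $0$ and $n$. There are $\sigma',\sigma\in\Sym(n)$ of types $I,J$, generating a transitive group, such that $\sigma=\sigma'\tau$ with $\tau$ a cycle of length $\ell(I)+\ell(J)-1$.
\end{lemma}

\begin{proof}
Cut $\{1,\dots,n\}$ into intervals according to $I$, and again according to $J$, and let $\sigma'$ and $\sigma$ rotate these intervals. Every $x<n$ is sent to $x+1$ by one of them, so they are transitive. They agree except at the $\ell(I)+\ell(J)-1$ right endpoints. The Riemann--Hurwitz formula gives $v(\tau)\ge\ell(I)+\ell(J)-2$, so $\tau$ is a single cycle on those endpoints.
\end{proof}

\begin{theorem}\label{thm:seed}
Let $\lambda$ be a passport of degree $d$ and genus $g$, and let $p$ be an odd prime with $d/2<p<d$ which is not a part of $\lambda$. If some seed of degree $e=d-p$ and cost at most $g$ fits $\lambda$, then $\lambda$ is realizable.
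\end{theorem}

\begin{proof}
We allow longer factorizations $\sigma_0\sigma_1\sigma_\infty\tau_1\cdots\tau_j=\mathrm{id}$, where $\tau_k$ has one marked cycle, of length $m_k\ge1$, and fixes all other points. The cost is defined by the same formula, summed over all factors. Let $\rho^i$ consist of the parts of $\lambda^i$ left after removing the unmarked cycle lengths of $\sigma_i$, together with the negatives of the marked cycle lengths. Its sum is $p$.

Suppose that $\rho^i$ has a nonempty submultiset of sum zero, and take a minimal one, say $I\cup(-J)$. On the marked cycles $J$, factor $\sigma_i$ as $\sigma'\tau$ by Lemma~\ref{lem:tree}. Leave the cycles of $\sigma'$ unmarked, mark $\tau$, and conjugate it to the end of the factorization. This deletes $I\cup(-J)$ from $\rho^i$. It raises $\sum v$ by $2\ell(J)-2$ and lowers $s$ by $\ell(J)-1$, so the cost is unchanged. Every orbit still has a mark. Repeat until no such submultiset remains.

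All subsums of $\rho^i$ lie in $[-e,p+e]$, and $e<p$. A proper subsum equal to $p$ would have a complement of sum zero. Also $\rho^i\ne\{p\}$. So $\rho^i$ is now reduced. Append identity factors, each with one marked fixed point, until the cost is $g$. If $\sigma_i$ has $s_i$ marks, then $\#\rho^i=\ell(\lambda^i)-e+v(\sigma_i)+2s_i$. Also $m_k+1=v(\tau_k)+2$. By \eqref{eq:RH}, the left side of \eqref{eq:balance} is
\[
(d+2-2g)-3e-3+(2g+2e)=p-1 .
\]

Take the points $b_k$ from Theorem~\ref{thm:glue}, with $D=1$. By the Riemann existence theorem, our factorization is the monodromy of a cover $\phi$ branched at $0,1,\infty,b_1,\dots,b_j$. As $e<p$, its marked cycles give the required sockets. The resulting cover $f$ realizes $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ones}]
Take three identity permutations of $d-p$ points, and mark all cycles of the third colour. This seed has cost zero.
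\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost}]
The number of partitions of $v\le d$ is $\exp(C\sqrt v+O(\log d))$, where $C=\pi\sqrt{2/3}$. At most $\exp(C\sqrt{v-d/5}+O(\log d))$ of them have more than $d/5$ parts. Subtracting $1$ from each part identifies partitions of $d$ with $d-v$ parts and partitions of $v$ with at most $d-v$ parts. For a passport, the three values $v_i$ sum to $2d-2+2g$. Taking them nearly equal gives $\exp(3C\sqrt{2d/3}+O(\log d))$ passports.

By the strict concavity of the square root, those with some $v_i\ge3d/4$ are fewer by a factor exponential in $\sqrt d$. So are those in which some partition has more than $d/5$ parts greater than $1$. In all the others, every partition has at least $d/20$ parts equal to $1$. For large $d$ there are four primes between $19d/20$ and $d$, and at most three of them are parts. Apply Theorem~\ref{thm:ones}.
\end{proof}

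\section{Flat surfaces}\label{sec:flat}

In this section we realize passports which differ from a regular Euclidean tiling in boundedly many parts. Let $(r_0,r_1,r_\infty)$ be $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Put $r=r_\infty$, let $\zeta$ be a primitive $r$th root of unity, and put $\OO=\ZZ[\zeta]$. The group $\Gamma=\OO\rtimes\langle\zeta\rangle$ acts on $\CC$. The quotient map $\wp\colon\CC\to\PP^1$ has local degree $r_i$ over $i$.

A \emph{pattern} of genus $g$ is a triple $\mu$ of finite multisets of positive integers, such that $\sum_i\sum_{a\in\mu^i}(1-a/r_i)=2-2g$ and the congruences $n\equiv|\mu^i|\pmod{r_i}$ have a common solution. The solutions form one residue class modulo $r$, the \emph{class} of $\mu$. For large $n$ in this class, adding parts $r_i$ to each $\mu^i$ gives a passport $\mu[n]$ of degree $n$ and genus $g$.

An entry $a\in\mu^i$ has \emph{curvature} $1-a/r_i$ and \emph{rotation} $\exp(2\pi\sqrt{-1}\,a/r_i)$. It is \emph{singular} if its rotation is not $1$. The \emph{order} of $\mu$ is the order of the group generated by the rotations. Its \emph{rank} is $2g-2$ plus the number of singular entries.

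\begin{proposition}\label{prop:flat}
Let $\mu$ be a pattern of rank at least $2$.
\begin{enumerate}
\item Suppose that $g=0$ and that one of the following holds:
\begin{enumerate}
\item[(a)] the order is $r$;
\item[(b)] all singular entries have the same colour;
\item[(c)] $r=6$, the order is $r_i\in\{2,3\}$, and $\mu^i$ has at least two singular entries.
\end{enumerate}
Then $\mu[n]$ is realizable for all large $n$ in some residue class modulo a power of $r$.
\item Suppose that, for each $i$, no prime divides $r_i$ and all entries of $\mu^i$. Then $\mu[n]$ is realizable for all large $n$ in the class of $\mu$.
\end{enumerate}
\end{proposition}

We use the following consequence of Kloosterman's circle method; see \cite{HB}, and \cite{Sa} for the congruence conditions.

\begin{theorem}\label{thm:quad}
Let $F$ be a nondegenerate rational quadratic form on a lattice $\Lambda$ of rank at least $4$. Fix a coset $x_0+\Lambda'$ of a sublattice of finite index, a nonempty open cone $\Omega$ on which $F>0$, and an integer $N\geq1$. Let $n$ be a sufficiently large integer. If, for every prime $q$, the equation $F(x)=n$ has a solution in $x_0+\Lambda'\otimes\ZZ_q$ outside $qN\Lambda\otimes\ZZ_q$, then it has a solution in $\Omega\cap(x_0+\Lambda')$.
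\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
\emph{Periods.} There is a genus $g$ curve $X$ with an $r$-differential whose divisor has one point of order $r(a/r_i-1)$ for each entry $a\in\mu^i$. For $g=0$ the points may be placed arbitrarily. For $g\ge1$ we are in case (2), with at least three singular entries. Existence then follows from the theorem of Gendron and Tahar \cite{GT}: for $r\geq3$ and $g\geq 1$, the only empty primitive strata with all orders greater than $-r$ are those in genus one with no singularities or with orders $(1,-1)$.

The differential defines a flat metric with cone angles $2\pi a/r_i$. Let $X^\circ$ be the complement of the singular points, and let $\mathcal L$ be the local system of $\OO$-modules of rank one given by the linear holonomy. Put
\[
V=H^1(X^\circ,\mathcal L\otimes_\OO\CC)=H^1_c(X^\circ,\mathcal L\otimes_\OO\CC).
\]
Its dimension is the rank of $\mu$. Let $\Lambda'\subseteq\Lambda$ be the images in $V$ of $H^1_c(X^\circ,\mathcal L)$ and $H^1(X^\circ,\mathcal L)$. By Poincar\'e duality, they are dual $\OO$-lattices for the skew-Hermitian form $\langle x,y\rangle=\int x\wedge\bar y$.

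The translation part of the holonomy is a class $x\in V$. Perturbing the edge vectors of a geodesic triangulation, and scaling, shows that all classes in some open cone $\Omega$ come from flat metrics with the same angles and linear holonomy. The area, divided by that of $\CC/\Gamma$, is
\[
F(x)=r\langle x,x\rangle/\theta,
\]
where $\theta$ is a square root of the discriminant of $\OO$.

\emph{Colours.} Let $\zeta_s$ be the rotation at a singular point $s$, and let $\zeta'$ generate the linear holonomy. There is an exact sequence
\[
H^1_c(X^\circ,\mathcal L)\to H^1(X^\circ,\mathcal L)\to\bigoplus_s\OO/(1-\zeta_s)\xrightarrow{\ \mathrm{sum}\ }\OO/(1-\zeta').
\]
In particular $r\Lambda\subseteq\Lambda'$. We claim that we can choose points $z_s\in\CC$, with $\wp(z_s)$ the colour of $s$, so that $\sum(1-\zeta_s)z_s\equiv0$ modulo $1-\zeta'$.

Suppose first that the order is $r$, as in (a) and (2). If $r=6$, then $1-\zeta'$ is a unit. If $r=3$, represent the colours by $z=k/(1-\zeta)$, $k=0,1,2$. An entry $a$ contributes $ak$, and the sum is $n(0+1+2)\equiv0$. If $r=4$, represent them by $1/2$, $1/(1-\zeta)$ and $0$. The contributions are $a$, $a$ and $0$, and the sum is $2n\equiv0$. In case (b), take all $z_s$ equal and use $\prod\zeta_s=1$. In case (c), $\OO/(1-\zeta')$ is a field with at least three elements. A singular entry of colour $i$ can contribute any nonzero element, and the others contribute zero. This proves the claim.

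We obtain a coset $x_0+\Lambda'$ in $\Lambda$. For $x\in\Omega\cap(x_0+\Lambda')$, a translate of the developing map has holonomy in $\Gamma$, and sends $s$ to $z_s$ modulo $\Gamma$. Shrink $\Omega$ slightly and let $x$ be large. We can then move each nonsingular cone point a bounded distance, to a point of its own colour, without changing $x$. The developing map followed by $\wp$ now realizes $\mu[F(x)]$. By periodicity, it follows that all values of $F$ on the coset lie in the class of $\mu$.

\emph{Degrees.} It remains to check the local conditions of Theorem~\ref{thm:quad}. If $q\nmid r$, then $\Lambda$ and $\Lambda'$ agree at $q$, and $F$ is nondegenerate modulo $q$ in at least four variables. So it represents all of $\ZZ_q$ primitively. For $q\mid r$ in part (1), fix $x_1\in\Omega\cap(x_0+\Lambda')$. The vectors $tx_1$ with $t\in1+r\ZZ_q$ represent all $n$ which are $q$-adically close to $F(x_1)$. This proves (1).

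For (2), let $\pi$ be the prime of $\OO$ over $q\mid r$. No element of the coset lies in $\pi\Lambda$. Indeed, a torsion class has the form $\sigma\mapsto(1-\chi(\sigma))c$, where $\chi$ is the linear holonomy and $(1-\zeta)c\in\OO$. An element of $\pi\Lambda$ would thus give
\[
z_s\in c+\pi(1-\zeta_s)^{-1}\OO+\OO\qquad\text{for all }s .
\]
If $r=3$ or $4$, all entries whose rotation has order $r$ would then have the same colour. If $r=6$, then $c\in\OO$, and all entries whose rotation has order $q$ would have colour $\infty$. Both conclusions contradict the hypothesis.

So $x_0\notin\Lambda'+\pi\Lambda$. By duality there is $y_0\in\Lambda'$ with $\langle\Lambda',y_0\rangle\subseteq\pi\OO$ and $\pi\nmid\langle x_0,y_0\rangle$. As $\langle y_0,y_0\rangle$ is purely imaginary and divisible by $\pi$, the number $\langle y_0,y_0\rangle/\theta$ is an integer, and is divisible by $q$ if $q$ is inert. Choose $\xi\in\OO\otimes\ZZ_q$ so that $y=\xi y_0$ satisfies $\Tr(\langle x_0,y\rangle/\theta)=1$. If $q$ is ramified we take $\xi$ divisible by $\pi$, which is possible because then $\Tr(\pi\OO/\theta)=\ZZ$. In either case
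\[
F(x_0+ty)=F(x_0)+r(t+at^2)\qquad\text{with }a\in q\ZZ_q .
\]
By Hensel's lemma, this takes every value in $F(x_0)+r\ZZ_q$, and the vectors are primitive.
\end{proof}

\begin{remark}\label{rem:slit}
In part (1) we may start with the cone points on the real line, in any order. The real segments between them are geodesic, and can be included in the triangulation. So we can arrange that one specified cone point is joined to two others by geodesic segments with disjoint interiors. By taking $x$ large, we can also arrange that each cone point has an embedded conical neighbourhood of any given radius.
\end{remark}

\section{Passports of large degree}\label{sec:large}

In this section we prove Theorem~\ref{thm:main}. Let $\lambda$ satisfy its hypotheses. Our strategy is to build a seed out of the parts which occur most often, and to use a few other parts to bring its degree into a suitable residue class.

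\subsection{Abundant parts}

By a theorem of Fogels \cite{F} (see also \cite{TZ}), there are constants $\vartheta<1$ and $L$ such that, for $q\geq2$ and $x\ge q^L$, every reduced class modulo $q$ contains a prime in $(x,x+x^\vartheta)$. Choose $c<1/10$ with $5c\le\delta$, $6c<1-\vartheta$ and $3cL<1$. Put
\[
B=2d^c,\qquad E=d^{1-7c/2},\qquad A=d^{1-3c}.
\]
Then $E=o(A)$, and $B$ times the largest part is $o(E)$. For large $d$ we have:

\medskip\noindent
(P)\quad \emph{If $D\le B$ and $q\le2B$, every reduced class modulo $q$ contains a prime $p$ with $E\le d-pD\le2E$.}
\medskip

\noindent
Such a prime exceeds $2E$, $B$ and every part of $\lambda$.

Call a part of $\lambda^i$ \emph{abundant} if it is at most $B$ and occurs at least $A$ times. At least half of the parts of $\lambda^i$ are at most $B$, so each partition has an abundant part. A seed of degree at most $2E$ cannot exhaust the copies of an abundant part.

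For an $e$-cycle $\sigma$, the seed $(\sigma,\sigma,\sigma^{-2})$ with every cycle marked fits any passport. We call it the \emph{trivial} seed; its cost is $\lfloor e/2\rfloor+2$. By (P) and Theorem~\ref{thm:seed}, we may therefore assume that $g<E+2$.

Let $r_i$ be the minimum of $7$ and the least abundant part of $\lambda^i$. Then $\ell(\lambda^i)\le d/r_i+6A$, so \eqref{eq:RH} gives $\sum1/r_i\ge1$ for large $d$. Up to order, the triple $(r_i)$ is of one of four types:
\begin{itemize}
\item \emph{cyclic}: it contains $1$;
\item \emph{dihedral}: it contains $2$ twice;
\item \emph{Platonic}: it is $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$;
\item \emph{flat}: it is $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{itemize}

\subsection{Cyclic and dihedral types}\label{sec:cyclic}

\begin{proposition}\label{prop:cyclic}
If $\lambda$ has cyclic or dihedral type, it is realizable.
\end{proposition}

\begin{proof}
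In the cyclic type, assume that $1$ is abundant in $\lambda^1$. Put $\nu=1$, and let $P$ be the multiset of all parts of $\lambda^0$ and $\lambda^\infty$. In the dihedral type, assume that $2$ is abundant in $\lambda^0$ and $\lambda^1$. Put $\nu=2$ and $P=\lambda^\infty$. In both types, call $w\mapsto\beta(w^a)$ a \emph{star}. It has degree $\nu a$, and local degree $a$ at $w=0$ and $w=\infty$. Its other local degrees over $0,1,\infty$ equal $\nu$.

Suppose first that the type is dihedral. Let $a$ be abundant in $\lambda^\infty$, and let $u,u'$ be two odd parts taken from $\lambda^0$ and $\lambda^1$. Draw a bipartite plane graph with two vertices of degrees $u,u'$, joined by a path and carrying $(u-1)/2$ and $(u'-1)/2$ unnested loops of $2a$ edges each. Mark its outer face. This is a seed of cost zero which fits $\lambda$. By varying the path, we obtain every odd degree in $[E,2E]$ if $u,u'$ have different colours, and every even degree if they have the same colour. If $d$ is even we are done, since both partitions have an odd part. If $d$ is odd, we are done unless each has exactly one odd part. Assume the latter from now on.

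In either type, a star with two marks has cost one, and this settles $g\ge1$. Let $g=0$.

\emph{Choice of $D$.} Let $M\le B$ be the greatest common divisor of the abundant parts in $P$. For $J\subseteq P$, with sum $|J|$, put $s(J)=d-\nu|J|$. Let $D$ be the minimum of $\gcd(s(J),M)$. It is odd if $\nu=2$. We claim that $D=1$ or $D\le M/5$. For an odd prime $q$, taking $J$ empty or equal to one part prime to $q$ makes $s(J)$ prime to $q$. This proves the claim, except when $\nu=1$ and $M$ has no prime factors other than $2$ and $3$. In that case $s(J)$ can be any subsum of $\lambda^0$. If the part $u$ is odd and the part $u'$ is prime to $3$, then one of $u$, $u'$, $u+u'$ is prime to $6$, so $D=1$.

Discarding subsets with sum divisible by $M$, we find a minimizing $J_0$ with fewer than $M$ elements. By (P), choose $p$ with $pD\equiv s(J_0)\pmod{\nu M}$ and $E\le e\le2E$, where $e=d-pD$. Every multiple of $M$ greater than $B^2$ is a sum of abundant parts. So we can enlarge $J_0$ to a multiset $J$ with $s(J)=pD$. For each $a\in J$ take a star. Regard one of its points $w=0,\infty$ as the part $a$ of $\lambda$, and the other as a socket. The stars have total degree $e$.

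\emph{The multisets $\rho^i$.} For a colour $i$ represented in $P$, let $\rho^i$ consist of the parts of $\lambda^i$ outside $J$ and the negatives of the orders of the sockets at $i$. Its sum is $pD=pD_i$. No subsum equals $lp$ with $0<l<D$. For $\nu=1$, such a subsum would be of the form $s(J')$, contrary to the minimality of $D$. For $\nu=2$, reversing the signs of its terms would give $s(J')=(D-2l)p$, with the same contradiction.

Suppose that $\rho^i$ has a minimal nonempty submultiset $I\cup(-I')$ of sum zero. Lemma~\ref{lem:tree} gives a rational function $\psi$ whose zeros and poles have orders $I$ and $I'$, in either order. Its only other ramification is at one point of local degree $m=\ell(I)+\ell(I')-1$. Replace the stars of $I'$ by $\beta\circ\psi$, whose points over $\psi=0,\infty$ now account for the parts $I$ and $I'$ of $\lambda$. Delete $I\cup(-I')$ from $\rho^i$, and record $m$ as one of the $m_k$. Since $e<p$, repeating this makes $\rho^i$ reduced.

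For a colour $i$ not represented in $P$, obtain $\rho^i$ from $\lambda^i$ by deleting $(d-p)/\nu$ parts equal to $\nu$. It is a partition of $p$, and is reduced. We must check that there are enough parts to delete. If $D=1$, this follows from abundance. Otherwise note that a partition represented in $P$ has at most $d/M+AB=(1+o(1))d/M$ parts. In the cyclic type, the parts of $\lambda^1$ greater than $1$ sum to at most
\[
2(d-\ell(\lambda^1))=2(\ell(\lambda^0)+\ell(\lambda^\infty)-2).
\]
In the dihedral type, $\sum(a-2)=2\ell(\lambda^\infty)-4$ over the parts $a$ of $\lambda^0$ and $\lambda^1$. Only two of these are odd, so those different from $2$ sum to at most $4\ell(\lambda^\infty)$. Both bounds are at most $(4+o(1))d/M$, while $p\ge(5-o(1))d/M$. So there are enough parts.

Altogether $\sum\#\rho^i+\sum(m_k+1)=(d+2)-(d-p)$, which is \eqref{eq:balance}. Take the points $b_k$ of Theorem~\ref{thm:glue}, and write $b_k=\beta(y_k)$. The maps $\beta$ and $y\mapsto y^D$ are both injective on the residue disc of $y_k$. Scale the $k$th function $\psi$ so that its distinguished point lies over $y_k^D$. By \eqref{eq:gamma}, $\beta\circ\psi$ then has a socket of order $m_k$ at $b_k$. Theorem~\ref{thm:glue} gives a connected cover of degree $d$, branched only over $0,1,\infty$, with passport $\lambda$.
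\end{proof}

\subsection{Platonic types}

\begin{proposition}\label{prop:platonic}
If $\lambda$ has Platonic type, it is realizable.
\end{proposition}

\begin{proof}
Let $(r_0,r_1,r_\infty)=(2,3,n)$, let $G$ be $A_4$, $S_4$ or $A_5$ according as $n=3,4,5$, and let $\pi_G\colon\PP^1\to\PP^1/G$ be the quotient map. With one point marked, $\pi_G$ is a seed of cost zero. For each prime $q$ dividing $\gcd(d,|G|)$, we construct a seed of cost zero whose degree is prime to $q$ and divisible by the other prime factors of $|G|$.

For $q$ odd, choose a colour $i$ with $r_i=q$, and a part $u$ of $\lambda^i$ prime to $q$. Place the two fixed points of the stabilizer of a point over $i$ at $0$ and $\infty$. Then $\pi_G(w^{u/q})$ is a rational function of degree $u|G|/q$. It has local degree $u$ at $w=0$, over $i$, and we mark $w=\infty$. Its other local degrees are the $r_k$.

Let $q=2$. A Sylow $2$-subgroup of $G$ is dihedral of order $2a$, where $a=4$ if $n=4$ and $a=2$ otherwise. Let $u$ be an odd part of $\lambda^0$. Let $u'$ be an odd part of $\lambda^\infty$ if $a=4$, and a second odd part of $\lambda^0$ if $a=2$; the latter exists because $d$ is even. Consider the Schwarz map of the hypergeometric equation with exponent differences $u/2$, $1/2$, $u'/a$. Its monodromy is generated by two involutions whose product has order $a$. Identify this group with the Sylow subgroup, so that the first involution is a transposition when $n=4$. Composing with $\pi_G$ gives a rational function of degree
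\[
\frac{|G|}{2a}\Big(\frac{a(u-1)}2+u'\Big).
\]
Its local degrees at the first and third singular points are $u$ and $u'$, in the correct colours, and we mark the second. Its other local degrees are the $r_k$.

These seeds use different parts of $\lambda$, apart from the abundant ones. If $e_1$ is their total degree, then $d-e_1$ is prime to $|G|$. Choose $p\equiv d-e_1\pmod{|G|}$ by (P), add copies of $\pi_G$ to reach degree $d-p$, and apply Theorem~\ref{thm:seed}.
\end{proof}

\subsection{Flat types}

\begin{proposition}\label{prop:flattype}
If $\lambda$ has flat type, it is realizable.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:flat}. For a sublattice $\OO'\subseteq\OO$, the torus $\CC/\OO'\to\CC/\Gamma$ with one mark is a seed of cost one, whose degree is an arbitrary multiple of $r$. Adding a trivial seed of degree less than $r$ gives a seed of any degree with cost at most $5$. So we may assume that $g\le4$.

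Call a part $a$ of $\lambda^i$ \emph{convex} if $a<r_i$, and let $\kappa$ be the total curvature of the convex parts. The other parts have total curvature at least $-\kappa-6$. Let $\kappa_0$ be a large absolute constant.

Suppose that $\kappa<\kappa_0$. Then the parts different from $r_i$ form one of finitely many patterns. Each colour has a singular entry, and Proposition~\ref{prop:flat}(2) applies unless $g=0$ and there are exactly three singular entries. In that case their total curvature is at most $\sum(1-1/r_i)=2$, and any other entry has negative curvature. So the three entries equal $1$, there are no others, and $\lambda$ is Euclidean. This was excluded.

Suppose now that $\kappa\ge\kappa_0$. There are at most eight kinds of convex part. A \emph{batch} consists of $60r_i/(r_i-a)$ copies of one convex part $a$ of $\lambda^i$. It has curvature $60$, and its sum is divisible by $r_i$. A batch together with an entry $59r_k$, of any colour $k$, is a pattern of genus zero and class $0$, which we call a \emph{bubble}. It satisfies (b) of Proposition~\ref{prop:flat}. Marking its large entry gives seeds of cost zero in all large degrees of a progression, which consists of multiples of $r$ and has modulus a power of $r$. By (P), it is therefore enough to find a further seed of cost zero, of degree $e_1=o(E)$ with $d-e_1$ prime to $r$, which leaves one batch unused. If $d$ is prime to $r$, nothing is needed.

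\emph{A bounded pattern.} Otherwise fix a part $u^*$ of $\lambda$ of least curvature, and a kind $a$ of convex part with total curvature at least $\kappa/8$. For each prime $q\mid d$, each partition has at least two parts prime to $q$, and hence one other than $u^*$. We take three batches of $a$, at most two extra copies of $a$, and at most two \emph{chosen} parts other than $u^*$. We also specify a colour for the mark, as follows.
\begin{itemize}
\item If $r=3$, choose parts in two different colours which are congruent and nonzero modulo $3$. The mark has the third colour.
\item If $r=4$, choose odd parts in colours $0$ and $1$. The mark has colour $\infty$.
\item If $r=6$, choose an odd part in colour $0$ if $2\mid d$, and a part $u'$ prime to $3$ in colour $1$ if $3\mid d$. The mark has colour $\infty$. We modify this in two cases.
\begin{itemize}
\item Suppose that $\gcd(d,6)=3$ and that $a\in\{2,4\}$ has colour $\infty$. Add extra copies of $a$ with sum congruent to $-u'$ modulo $3$, and give the mark colour $1$.
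\item Suppose that $\gcd(d,6)=2$ and that $a=3$ has colour $\infty$. If $u^*$ is not in $\lambda^\infty$, choose also a part of $\lambda^\infty$ prime to $3$. If it is, choose a second odd part of $\lambda^0$, add one extra copy of $a$, and give the mark colour $0$.
\end{itemize}
\end{itemize}
In each case there is a class $n$ modulo $r$, with $d-n$ prime to $r$, such that in both unmarked colours $i$ the entries sum to $n$ modulo $r_i$.

Replace each chosen part, of colour $i$, by its least positive residue modulo $59r_i$. The entries now have total curvature $\kappa'>1$. Give the mark, of colour $k$, the value $r_k(\kappa'-1)$. Since $\sum1/r_i=1$, this is an integer, and the entries of colour $k$ now also sum to $n$ modulo $r_k$. We have obtained one of finitely many patterns of genus zero. It has order $r$ if $r=3$ or $4$. If $r=6$, it either has order $6$ or satisfies (c); this is the purpose of the two modifications. Fix a realization of it in which, by Remark~\ref{rem:slit}, geodesic segments join the mark to the chosen points.

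\emph{Restoring the chosen parts.} Consider a chosen point, of colour $i$. Realize a bubble made from an unused batch and an entry $59r_i$ of colour $i$, so that the large cone point has a conical neighbourhood of radius greater than the length of our segment. The bubble contains a segment starting at that point and covering the same path in $\PP^1$ as our segment. Slit both surfaces along these segments and glue them crosswise.

The result is a rational function. Its local degree at the chosen point has risen by $59r_i$, and that at the mark by $r_k$. Its only new local degrees are the batch and the regular values $r_0,r_1,r_\infty$. Its degree has risen by a bounded multiple of $r$. A copy of the segment survives, so we can repeat the operation until each chosen part has its original value.

It remains to count batches. No chosen part has smaller curvature than $u^*$. So the sum of $u/r_i$ over the chosen parts $u$ is at most $\frac23(\kappa+9)$, and we need at most $2(\kappa+9)/177$ bubbles. After forming the bounded pattern and reserving one batch, at least $\kappa/60-13$ batches remain. This is enough if $\kappa_0$ is large. The final seed has degree $e_1\equiv n\pmod r$, which is at most a constant times the largest part, and so is $o(E)$.
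\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:cyclic}, \ref{prop:platonic} and~\ref{prop:flattype} cover all four types.
\end{proof}

\end{document}
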